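\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\up}{\mathbb{U}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Bl}{\mathsf{B}}
\newcommand{\Ga}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Reciprocity and density points of the discreteness locus]
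{Kleinian reciprocity at degenerate ends and density points of the
discreteness locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated, torsion-free Kleinian group is
geometrically finite if and only if it is a Lebesgue density point of the set
of discrete representations. At every geometrically infinite group this set is
porous: on arbitrarily small scales there are balls of definite relative size
containing no discrete representation. No assumption is made on the injectivity
radius, and parabolic elements are allowed. We also prove that the closure of a
Bers slice is porous at each of its geometrically infinite points. The proof
uses a form of Kleinian reciprocity for degenerate ends, which forces
exponential growth of the differentials of trace functions, and a rescaling
argument, which excludes this growth at a point where porosity fails.
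\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The deformation space of a convex cocompact Kleinian group can be studied from
two sides. From the inside it is described by the conformal boundary of the
quotient 3-manifold. L.~Takhtajan and L.-P.~Teo \cite{TT} showed, for a large
class of groups, that the regularized volume of this manifold is given by the
Liouville action, which is a potential of the Weil-Petersson metric, and they
derived from it C.~McMullen's Kleinian reciprocity \cite{McM3}. From the
outside the deformation space is a domain in the character variety. Since the
work of L.~Bers \cite{Bers} it has been known that its boundary contains groups
of two kinds: geometrically finite groups with cusps, and geometrically
infinite groups, for which a part of the conformal boundary has disappeared.

It is natural to ask how the geometry of a group is reflected in the shape of
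the set of discrete representations near it. By theorems of A.~Marden
\cite{Mar} and D.~Sullivan \cite{Sul}, the interior points of the set of
discrete faithful representations are the geometrically finite groups without
rank one cusps. This does not distinguish the two kinds of boundary points.
Moreover, complex dynamics suggests that a geometrically infinite group might
look like an interior point under magnification. In the dictionary of
\cite{McM1}, degenerate groups correspond to infinitely renormalizable
polynomials, and M.~Lyubich \cite{Lyu} proved Milnor's conjecture that
magnifications of the Mandelbrot set at the Feigenbaum point converge to the
whole plane.

In this paper we show that this never happens at a geometrically infinite
Kleinian group, and we obtain a pointwise characterization of geometric
finiteness.

Throughout, a Kleinian group is a finitely generated, torsion-free,
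non-elementary discrete subgroup $\Ga$ of $\PSL(2,\CC)$. Its region of
discontinuity may be empty. We fix a lift of $\Ga$ to $\SL(2,\CC)$. Let $\X$ be
the variety of characters of representations $\Ga\to\SL(2,\CC)$ for which all
elements of rank two abelian subgroups have trace $\pm2$. Near the character of
the inclusion, which we also denote by $\Ga$, it is a complex manifold. Choose
local coordinates centered at $\Ga$, and let $B(r)$ be the ball of radius $r$
about the origin. A set is \emph{porous at} $\Ga$ if there are $\vep>0$ and
$r_k\to0$ such that $B(r_k)$ contains a ball of radius $\vep r_k$ disjoint from
the set. Equivalently, its magnifications at $\Ga$ do not converge to the whole
tangent space.

\begin{theorem}\label{main}
For a Kleinian group $\Ga$ the following are equivalent.
\begin{itemize}
\item[(i)] $\Ga$ is geometrically finite.
\item[(ii)] The set of discrete faithful characters in $\X$ has Lebesgue
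density one at $\Ga$.
\item[(iii)] The set of discrete characters in $\X$, faithful or not, is not
porous at $\Ga$.
\end{itemize}
\end{theorem}

Thus a group is geometrically finite exactly when a random small perturbation
of it is discrete with probability tending to one. The main implication is
(iii)$\Rightarrow$(i). It strengthens Sullivan's theorem, in which all nearby
representations are assumed to be faithful, and are consequently discrete. Here
it is enough that every character at distance $r$ from $\Ga$ lies within $o(r)$
of a discrete one.

Our second result is the corresponding statement for the Bers embedding.

\begin{theorem}\label{bers}
Let $Y$ be a compact Riemann surface of genus $g>1$. In the affine space of
projective connections on $Y$, the set of connections with discrete monodromy
is porous at every geometrically infinite point of the boundary of the Bers
slice. In particular, so is the closure of the slice.
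\end{theorem}

By Lebesgue's density theorem, the geometrically infinite groups in these
theorems form sets of measure zero. The theorems themselves concern every such
group, including those with arbitrarily short geodesics.

We use the bi-Lipschitz model of a degenerate end, stated in Section 2.2. For
ends which are incompressible relative to the cusps it is established in the
papers of Y.~Minsky \cite{Min2} and of J.~Brock, R.~Canary and Y.~Minsky
\cite{BCM}. These papers suffice for Theorem \ref{bers}, and for Theorem
\ref{main} whenever $\Ga$ is geometrically finite or has at least one
incompressible degenerate end. In the remaining case we rely on the extension
of the model theorem to compressible ends; see Remark \ref{status} for its
sources.

The proof compares two estimates. The model of an end is assembled from blocks
$\Bl_1,\Bl_2,\dots$ of bounded geometry. The block $\Bl_n$ closes up a solid
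torus whose meridian has length about $w_n\ge2$, and the numbers $w_n$ may grow
arbitrarily fast. Let $r_n$ be the radius of the largest ball on which the
characters of the first $n$ blocks change by at most one, and set
\[
\Lambda_n=\sum_{i=1}^n\log w_i .
\]
First, for every degenerate end,
\begin{equation}\label{fast}
\liminf_{n\to\infty}\frac{\log(1/r_n)}{\Lambda_n}>0 .
\end{equation}
To prove this, we use the Green operator of the 3-manifold to attach a tangent
vector $v_\g$ to each simple closed curve $\g$ in the end. Kleinian reciprocity
expresses the symmetry of a kernel on the conformal boundary (see \cite{McM3}
and \cite[Section 6.4]{TT}). In its place we use the symmetry of the Green
operator, which gives
\[
d\tr_{\g'}(v_\g)-d\tr_\g(v_{\g'})=\pm\{\g,\g'\},
\]
where the right-hand side is Goldman's bracket \cite{Gol1}. It follows that
every block multiplies a certain Gram determinant by at least $1+cw_n^2$. This
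estimate is related to the inflexibility theorems of \cite{McM1,BB}. Working
with the determinant allows different blocks to expand different directions.

Second, if the discrete characters are not porous at $\Ga$, then
\begin{equation}\label{slow}
\lim_{n\to\infty}\frac{\log(1/r_n)}{\Lambda_n}=0 .
\end{equation}
This is a rescaling argument in the spirit of L.~Zalcman \cite{Zal}. Limits of
rescaled families consist of discrete groups, so their traces omit values and
are subject to the theorems of Schottky and Liouville. The main difficulty
comes from the large tubes. For these we write the triviality of the meridian
as a quadratic equation for a shear parameter, with coefficients bounded by a
power of $w_n$. The relation between such parameters and the shapes of tubes
goes back to \cite{Min1}.

The paper is organized as follows. Section 2 collects the facts about
characters and about the model. In Section 3 we prove the reciprocity formula
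and \eqref{fast}, and in Section 4 we prove \eqref{slow}. Section 5 treats
geometrically finite groups and completes the proof of Theorem \ref{main}.
Section 6 contains the proof of Theorem \ref{bers}.

\section{Characters and the model of an end}

\subsection{Characters}
For $\g\in\Ga$ let $\tr_\g$ be the corresponding trace function. The variety
$\X$ is smooth at $\Ga$. Its tangent space consists of the classes $v\in
H^1(\Ga,\mathfrak{sl}(2,\CC))$ such that $d\tr_p(v)=0$ for all $p$ in rank two
abelian subgroups \cite[Section 8.8]{Kap}.

By the character of a pair or a triple of matrices we mean the vector of traces
of their ordered products without repetitions. Every other trace is a
polynomial in these. A representation is \emph{non-elementary} if its image
contains two loxodromic elements without a common fixed point. It is then
irreducible, and is determined up to conjugation by its character. We use the
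following standard facts.
\begin{itemize}
\item[\textbf{C1}] For a finitely generated group, the non-elementary
characters form an open set, and the discrete non-elementary characters form a
closed set.
\item[\textbf{C2}] Let the pairs $(A_k,C_k)$ converge to an irreducible pair.
If the characters of $(A_k,C_k,C_k')$ are bounded, then so are the matrices
$C_k'$.
\item[\textbf{C3}] Let two sequences of pairs converge to irreducible pairs. If
$B_k\in\SL(2,\CC)$ conjugates the first sequence to the second, then the $B_k$
are bounded and their limit points agree up to sign.
\end{itemize}
The closedness in \textbf{C1} is the theorem of J\o rgensen and Klein
\cite{JK}, since irreducible representations with bounded characters can be
conjugated into a compact set. Property \textbf{C2} holds because $I,A,C,AC$ is
a basis of the matrix algebra when $(A,C)$ is irreducible. Property \textbf{C3}
is Schur's lemma applied to the limit points of $B_k/\|B_k\|$.

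\subsection{The model}
Let $M=\Ga\backslash\up^3$, and let $M^0$ be the complement of standard
neighborhoods of its cusps. In Sections 2--4 we assume that $\Ga$ is
geometrically infinite. By the tameness theorem \cite{Ag,CG}, $M^0$ has a
degenerate end with a neighborhood
\[
\E\simeq S\times[0,\infty),
\]
where $S$ is a compact oriented surface. The model theorem
(\cite[Section 8]{Min2}, \cite{BCM}), with the blocks numbered by a resolution
of the hierarchy, gives the following description of $\E$.

\begin{itemize}
\item[\textbf{M1}] There is a sequence $P_0,P_1,\dots$ of pants decompositions
of $S$. The decomposition $P_n$ is obtained from $P_{n-1}$ by an elementary
move, which replaces a curve $a_n$ by a curve $b_n$ in a one-holed torus or a
four-holed sphere $W_n$. For each curve, the indices $n$ for which it belongs
to $P_n$ form an interval.

\item[\textbf{M2}] Outside a compact set, $\E$ is a union of blocks and tubes
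with disjoint interiors. The block $\Bl_n$ is $W_n\times[-1,1]$ with the
trenches $\mathrm{collar}(a_n)\times[-1,-\frac12)$ and
$\mathrm{collar}(b_n)\times(\frac12,1]$ removed. Blocks are glued along the
pairs of pants at levels $\pm1$. The product structure of $\E$ can be chosen so
that the middle part $W_n\times[-\frac12,\frac12]$ of $\Bl_n$ is $W_n\times
J_n$, where $J_1<J_2<\cdots$ are disjoint intervals. If $a_n=b_m$, then the
tube of this curve is
\[
U_n=\mathrm{collar}(a_n)\times[\max J_m,\min J_n].
\]
Its boundary consists of one annulus on $\Bl_n$, called the top annulus, and of
annuli on blocks $\Bl_i$ with $m\le i<n$.

\item[\textbf{M3}] The hyperbolic metric on $\E$ is bi-Lipschitz equivalent to
a model metric with the following properties. Each block, with its product
structure, is isometric to one of finitely many standard blocks. Each torus
$\partial U_n$ is Euclidean, and its annuli are bounded by geodesics of a fixed
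length. Each $U_n$ is isometric to a round tube about a closed geodesic in a
hyperbolic 3-manifold.
\end{itemize}

\begin{remark}\label{status}
If $S$ is incompressible, this is the Bilipschitz Model Theorem of \cite{BCM}
applied to the cover associated with $\pi_1(S)$. The extension to compressible
ends is outlined in \cite[Section 1.3]{BCM}. The general case is treated, with
a variant of the model, in B.~Bowditch's manuscript \cite{Bow}, and a reduction
to the incompressible case for groups without parabolics is sketched in
\cite[Appendix]{Mj}. We use only \textbf{M1}--\textbf{M3}, for one end, and the
bi-Lipschitz constant may depend on $\Ga$.
\end{remark}

Below, $c$ and $C$ denote positive constants independent of $n$. The curves
$a_n$ are distinct. Hence for all large $n$ we have $a_n=b_m$ for some $m<n$,
and $m\to\infty$ with $n$. For these $n$ set
\[
w_n=2+\text{(length of the meridian of $\partial U_n$)},
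\]
and set $w_n=2$ for the others.

In $W_n$ choose a third curve adjacent to both $a_n$ and $b_n$ in the Farey
graph, making the choice once for each standard block. These three curves,
together with the components of $\partial W_n$ pushed into the interior, are
the \emph{standard curves} of $\Bl_n$. Let $F_n$ be the vector of their trace
functions. By the Fricke-Vogt theorem (see \cite{Gol2}), $F_n$ determines the
character of $\pi_1(W_n)$ polynomially. Standard curves have bounded length, so
that
\begin{equation}\label{bounded}
|F_n(\Ga)|\le C .
\end{equation}

\begin{lemma}\label{nonel}
For large $n$, the fundamental group of every gluing pair of pants of $\Bl_n$
has non-elementary image in $\Ga$.
\end{lemma}
\begin{proof}
Otherwise the image is abelian. The commutator of two generators is then
represented by a loop of bounded length in $\Bl_n$, which is essential in $\E$
and bounds a disk of bounded diameter in $M$. For large $n$ this disk lies in
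the union of $\E$ and of the parts of the cusps above $\partial
S\times[0,\infty)$. This union retracts onto $\E$, which is a contradiction.
\end{proof}

By \textbf{C1}, limits of the characters of these groups are also
non-elementary.

\subsection{Chains around a tube}
Fix free generators for each standard block as follows. Let $a$ represent the
curve $a_n$. For a four-holed sphere take $a,c^+,c^-$, where $\la a,c^\pm\ra$
are the groups of the two pairs of pants adjacent to $a_n$. For a one-holed
torus take a geometric basis $a,b$, and set
\[
c^+=bab^{-1},\qquad c^-=b^{-1}ab.
\]
Again $\la a,c^\pm\ra$ are the pants groups on the two sides of the axis of
$a$.

We say that a tuple of elements of $\pi_1(S)$ is \emph{carried by} $\Bl_i$ if
it is simultaneously conjugate to a tuple of words of length at most $L$ in the
generators of $\pi_1(W_i)$. The constant $L$ is fixed by the next lemma. The
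character of such a tuple is obtained from $F_i$ by one of finitely many
polynomial maps.

\begin{lemma}\label{chain}
There is $L$ such that, for all large $n$, the elements $a,c^\pm$ of $\Bl_n$
are joined by a chain
\[
c^+=c_0,\ c_1,\ \dots,\ c_l=c^-,\qquad l\le Cw_n,
\]
in $\pi_1(S)$ with the following properties. Each pair $(a,c_j)$ generates the
group of a gluing pair of pants adjacent to $U_n$. Each triple
$(a,c_{j-1},c_j)$ is carried by a block $\Bl_i$ adjacent to $U_n$ with $i<n$.
\end{lemma}
\begin{proof}
Consider the lift of $U_n$ to the universal cover of $\E$ which is stabilized
by $a$. Its boundary is a flat cylinder of circumference less than $w_n$.
Parallel lines divide it into strips whose widths are bounded above and below.
Each strip lies on a lifted block, each line lies on a lifted gluing pair of
pants, and $a$ translates along the lines by a fixed distance.

For a point $y$ on a line, choose $c(y)$ so that $a$ and $c(y)$ generate the
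stabilizer of the corresponding pair of pants, and $c(y)$ moves $y$ a bounded
distance within it. There are points $y^\pm$ on the two sides of the top strip,
at bounded distance from each other, for which we can take $c(y^\pm)=c^\pm$.
Going around the cylinder the other way, they are joined by a straight segment
of length at most $w_n+C$.

On this segment mark its intersections with the lines, and also points at unit
spacing. Move every marked point to the nearest line. We obtain points
$y^+=y_0,\dots,y_l=y^-$ with $l\le Cw_n$. Consecutive points lie at bounded
distance in a common closed strip different from the top one. Set $c_j=c(y_j)$.
Then $a,c_{j-1},c_j$ are represented by loops of bounded length, with a common
base point, in the block containing that strip.
\end{proof}

\section{Reciprocity and growth of differentials}

\subsection{The Green operator}
Let $E\to M$ be the flat bundle with fiber $\mathfrak{sl}(2,\CC)$ associated
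with the adjoint action. It has the canonical Hermitian metric, given at a
point of $\up^3$ by the Hilbert-Schmidt norm invariant under the stabilizer of
that point. For a loop $\g$, the traceless part of its holonomy is a flat
section $\xi_\g$ of $E$ along $\g$. We identify
$H^1(\Ga,\mathfrak{sl}(2,\CC))$ with $H^1(M,E)$ so that
\begin{equation}\label{dtr}
d\tr_\g[\alpha]=\int_\g\tr(\alpha\,\xi_\g).
\end{equation}
Forms are allowed to have locally square integrable coefficients, and $d$ is
understood in the weak sense. They can therefore be transported by bi-Lipschitz
maps. For a 1-form $\alpha$ and a 2-form $\sigma$ set
\[
\la\alpha,\sigma\ra=\int_M\tr(\alpha\wedge\sigma),
\]
and let $\|\cdot\|$ be the $L^2$-norm.

\begin{lemma}\label{green}
There is a bounded linear operator $G$ from closed $E$-valued 2-forms in $L^2$
to 1-forms in $L^2$ such that
\[
dG\sigma=\sigma\quad\text{and}\quad\la G\sigma,\sigma'\ra=\la
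G\sigma',\sigma\ra .
\]
\end{lemma}
\begin{proof}
The Weitzenb\"ock formula of Matsushima and Murakami (\cite{MM}; see also
\cite[Section 1]{HK}) gives
\[
\|d\alpha\|^2+\|d^*\alpha\|^2\ge c\|\alpha\|^2
\]
for compactly supported $E$-valued 1-forms on a hyperbolic 3-manifold. The
trace form identifies $E$ with its dual, so the Hodge star gives the same
inequality for 2-forms. Since $M$ is complete, the Laplacian $\Delta$ on square
integrable 2-forms is invertible. Set $G=d^*\Delta^{-1}$. For the symmetry,
apply Stokes' theorem to $\tr(G\sigma\wedge G\sigma')$. This is legitimate
because $M$ is complete and both the form and its differential are integrable.
\end{proof}

\subsection{Reciprocity}
Let $\g$ be an oriented simple closed curve in the interior of $S$. Let $f$ be
a function increasing from $0$ to $1$ across an annular neighborhood of $\g$.
The section $\xi_\g$ extends as a flat section over the product of this annulus
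with $[0,\infty)$, and
\[
\eta_\g=df\otimes\xi_\g
\]
is a closed form on $\E$. Its class on $S$ is the infinitesimal twist along
$\g$. Goldman's bracket is
\[
\{\g,\g'\}=\int_S\tr(\eta_\g\wedge\eta_{\g'})
=\sum_{y\in\g\cap\g'}\pm\tr(\xi_\g\xi_{\g'})(y)=\pm\, d\tr_{\g'}[\eta_\g].
\]
For a compact interval $I\subset(0,\infty)$, let $h_I$ be a function of the
height which is $0$ below $I$ and $1$ above it. Define forms on $M$, vanishing
outside $\E$, by
\[
\theta_\g=h_I\,\eta_\g,\qquad\sigma_\g=d\theta_\g=dh_I\wedge\eta_\g .
\]
We say that $\g$ is \emph{placed in} $I$. The form $\sigma_\g$ is the product
of $\xi_\g$ and a Thom form of $\g$. Choosing the direction in which $f$
increases appropriately, we get from \eqref{dtr} that
\begin{equation}\label{thom}
d\tr_\g[\alpha]=\la\alpha,\sigma_\g\ra
\end{equation}
for every closed $\alpha$. Set
\[
v_\g=[G\sigma_\g-\theta_\g]\in H^1(M,E).
\]

\begin{proposition}[Reciprocity]\label{recip}
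Let $\g$ and $\g'$ be placed in intervals $I<I'$. Then
\[
d\tr_\g(v_{\g'})=\la G\sigma_{\g'},\sigma_\g\ra
\quad\text{and}\quad
d\tr_{\g'}(v_\g)-d\tr_\g(v_{\g'})=\pm\{\g,\g'\}.
\]
\end{proposition}
\begin{proof}
The form $\theta_{\g'}$ vanishes on the support of $\sigma_\g$, so the first
formula follows from \eqref{thom}. On the support of $\sigma_{\g'}$ we have
$\theta_\g=\eta_\g$. Integrating over the height, we get
$\la\theta_\g,\sigma_{\g'}\ra=\pm\{\g,\g'\}$. The second formula now follows
from \eqref{thom} and the symmetry of $G$.
\end{proof}

Let $\mathcal{V}\subset H^1(M,E)$ be the space of classes having a closed
representative which is square integrable on $M\setminus\E$. It contains all
the classes $v_\g$.

We have $\mathcal{V}\subset T_\Ga\X$. Indeed, let $p$ belong to the group of a
rank two cusp. On closed forms, $d\tr_p$ is given by the pairing with
$dh\wedge\eta\otimes\xi_p$. Here $\eta$ is a fixed closed form on the cusp
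torus dual to $p$, and $h$ increases from $0$ to $1$ between the depths $\tau$
and $\tau+1$. The $L^2$-norm of $\eta$ on the torus is independent of the depth,
while $|\xi_p|=O(e^{-\tau})$. Letting $\tau\to\infty$, we see that $d\tr_p$
vanishes on $\mathcal V$.

\begin{definition}
A complex submanifold $\Sigma\subset\X$ passing through $\Ga$ is \emph{full} if
$T_\Ga\Sigma\supset\mathcal{V}$.
\end{definition}

In particular, a neighborhood of $\Ga$ in $\X$ is full. For the rest of
Sections 3 and 4 we fix a full submanifold $\Sigma$, with coordinates
$t\in\CC^N$ centered at $\Ga$ and defined near $\overline{B(1)}$. We regard the
$F_n$ as functions of $t$.

\subsection{Growth}
Consider the Hermitian forms
\[
Q_n(v)=|v|^2+\sum_{i=1}^n|dF_i(v)|^2,\qquad v\in T_\Ga\Sigma=\CC^N .
\]

\begin{lemma}\label{bracket}
For every large $n$ there is a standard curve $\g$ of $\Bl_n$ with
$|\{a_n,\g\}|\ge c$.
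\end{lemma}
\begin{proof}
These brackets are polynomials in $F_n(0)$. If the lemma fails, then by
\eqref{bounded} there is a limit representation of the group of a standard
surface $W$ for which they all vanish. By Lemma \ref{nonel} it is irreducible
on the components of $W\setminus a$. At an irreducible representation of a free
group, the differentials of generators of the character ring separate
$H^1(W,E)$. Hence $\eta_a=d\psi$ for a section $\psi$. On each complementary
pair of pants $\psi$ is flat, and so it vanishes there by irreducibility.
Integrating across the collar of $a$ gives $\xi_a=0$. Then $a$ has central
holonomy, which contradicts the irreducibility of $\la a,c^+\ra$.
\end{proof}

\begin{theorem}\label{growth}
For all large $n$,
\[
\det Q_n\ge(1+cw_n^2)\det Q_{n-1}.
\]
\end{theorem}
\begin{proof}
Since $Q_n-Q_{n-1}=|dF_n|^2$ is non-negative, it suffices to find $v\in
\mathcal{V}$ with
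\begin{equation}\label{goal}
|dF_n(v)|\ge c\quad\text{and}\quad Q_{n-1}(v)\le Cw_n^{-2}.
\end{equation}

Place the standard curves of each $\Bl_i$ in the interior of $J_i$, using forms
chosen once for each standard block. The resulting forms $\sigma_\g$ have
uniformly bounded norms. There are at most seven in each block, and those in
different blocks have disjoint supports.

Suppose that $\theta$ is supported in $\E$ and vanishes on the middle parts of
$\Bl_1,\dots,\Bl_{n-1}$ and near a fixed compact core of $M$. Suppose also that
$\sigma=d\theta$ has compact support. Then $v=[G\sigma-\theta]$ belongs to
$\mathcal V$, and
\begin{equation}\label{past}
Q_{n-1}(v)\le C\|G\sigma\|^2\le C\|\sigma\|^2 .
\end{equation}
Indeed, by \eqref{thom}, for $i<n$ the term $|dF_i(v)|^2$ is bounded by a
constant times the integral of $|G\sigma|^2$ over $\Bl_i$. The term $|v|^2$ is
bounded by a constant times its integral over a neighborhood of the core.

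\emph{Large $w_n$.} Let $\varrho$ be the radius of the model tube $U_n$, and
$\lambda$ the complex length of its core. The meridian has length
$2\pi\sinh\varrho$. The curve $a_n$ on $\partial U_n$ has a fixed length, which
is at least $|\lambda|\sinh\varrho$. Thus $\varrho>2$ and $|\lambda|\le C/w_n$.

In the universal cover of the tube, $a_n$ therefore moves every point within
distance $2$ of the axis by at most $C/w_n$. By \textbf{M3}, each point within
model distance $1$ of the axis is the center of a hyperbolic ball of definite
radius on which the displacement is at most $C/w_n$. An isometry with this
property is within $C/w_n$ of the identity. Hence
\begin{equation}\label{xi}
|\xi_{a_n}|\le C/w_n
\end{equation}
on the unit neighborhood of the core of $U_n$.

Place $a_n$ so that $\sigma_{a_n}$ is supported in the interior of $U_n$. Let
$\sigma$ be the product of $\xi_{a_n}$ and a uniformly bounded Thom form
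supported in the unit neighborhood of the core. Then $\|\sigma\|\le C/w_n$. The
two Thom forms define the same class in the compactly supported cohomology of
the interior of $U_n$. So we can change $\theta_{a_n}$ inside $U_n$ to a form
$\theta$ with $d\theta=\sigma$. By \eqref{past}, $v=[G\sigma-\theta]$ satisfies
the second inequality in \eqref{goal}. On $W_n\times J_n$ we have
$\theta=\eta_{a_n}$. For the curve $\g$ of Lemma \ref{bracket} this gives
\[
d\tr_\g(v)=\la G\sigma,\sigma_\g\ra\pm\{a_n,\g\}=\pm\{a_n,\g\}+O(1/w_n).
\]
Thus \eqref{goal} holds when $w_n$ exceeds some constant.

\emph{Bounded $w_n$.} Place $a_n$ and the curve $\g$ of Lemma \ref{bracket} in
standard intervals $I<I'$ inside $J_n$. By \eqref{past}, $Q_{n-1}$ is bounded
on both $v_{a_n}$ and $v_\g$. By Proposition \ref{recip}, one of these vectors
satisfies $|dF_n(v)|\ge\frac12|\{a_n,\g\}|$. This gives \eqref{goal}.
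\end{proof}

Let $r_n$ be the largest $r\le1$ such that
\[
|F_i(t)-F_i(0)|\le1\quad\text{for all $t\in B(r)$ and $i\le n$}.
\]

\begin{corollary}\label{cor-fast}
Inequality \eqref{fast} holds. In particular, $r_n\to0$.
\end{corollary}
\begin{proof}
By the Schwarz lemma, $\det Q_n\le(1+nr_n^{-2})^N$. Since $\log(1+cw^2)\ge
c'\log w$ for $w\ge2$, Theorem \ref{growth} gives $\log\det Q_n\ge
c'\Lambda_n-C$. Finally, $\Lambda_n\ge n\log2$, so that $\log n=o(\Lambda_n)$.
\end{proof}

\section{Rescaling}

In this section we prove the following statement.

\begin{theorem}\label{porous}
Let $\Ga$ be geometrically infinite and let $\Sigma$ be full. Then the set of
discrete characters in $\Sigma$ is porous at $\Ga$.
\end{theorem}

We assume the contrary and prove \eqref{slow}. The assumption means that for
every $x\in\CC^N$ and every sequence $\vep_k\to0$ of positive numbers there are
$x_k\to x$ such that the characters with coordinates $\vep_kx_k$ are discrete.
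We pass to subsequences without changing notation.

\subsection{Limit families}
\begin{lemma}\label{limit}
Let $\chi_k(t)$ be the characters of a sequence of pairs, or of triples, of
elements of $\Ga$, and let $\vep_k\to0$. Suppose that $\chi_k(\vep_kx)$
converges to $\chi(x)$ locally uniformly on a connected open set
$\mathcal{O}\ni0$, and that $\chi(0)$ is non-elementary. Then $\chi(x)$ is
discrete and non-elementary for every $x\in\mathcal O$.
\end{lemma}
\begin{proof}
The set of $x$ for which $\chi(x)$ is non-elementary is open and contains $0$.
For such $x$ choose $x_k\to x$ as above. The characters $\chi_k(\vep_kx_k)$ are
discrete, converge to $\chi(x)$, and are non-elementary for large $k$. By
\textbf{C1}, $\chi(x)$ is discrete. Using \textbf{C1} again, we see that the
set is also closed in $\mathcal O$.
\end{proof}

Consequently, no trace function of $\chi$ takes a value $2\cos\varphi$ with
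$\varphi/\pi$ real and irrational.

\subsection{Bounded tubes}
It is essential that the constant $\kappa$ in the next statement does not
depend on $m$ or $\Omega$.

\begin{proposition}\label{small}
There is $\kappa\in(0,1)$ with the following property. For any $m$ and
$\Omega$, if $n$ is sufficiently large and $w_{n+1},\dots,w_{n+m}\le\Omega$,
then
\[
r_{n+m}\ge\kappa r_n .
\]
\end{proposition}
\begin{proof}
Consider any infinite sequence of such $n$. We show by induction on $j\le m$
that the functions $F_{n+j}(r_nx)$ are locally uniformly bounded on $B(1)$. By
the definition of $r_n$, all the functions $F_i(r_nx)$ with $i\le n$ are
uniformly bounded there.

Take the chain $c_0,\dots,c_l$ of Lemma \ref{chain} for the index $n+j$. Since
$l\le C\Omega$, we may assume that $l$ is constant. By the induction
hypothesis, the rescaled characters of the triples $(a,c_{i-1},c_i)$ are
locally uniformly bounded, and we may assume that they converge. By Lemmas
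\ref{nonel} and \ref{limit}, the limit of each pair $(a,c_i)$ is irreducible at
every point of $B(1)$.

Let $x_n\to x\in B(1)$. Conjugate the representations with coordinates $r_nx_n$
so that the images of $a$ and $c_0$ converge. Applying \textbf{C2}
successively, we find that the images of $c_1,\dots,c_l$ are bounded. If
$W_{n+j}$ is a one-holed torus, then $b$ conjugates $(c_l,a)$ to $(a,c_0)$, and
its image is bounded by \textbf{C3}. In either case $F_{n+j}(r_nx_n)$ is
bounded. This completes the induction.

We may now assume that $F_{n+j}(r_nx)$ converges on $B(1)$ to a holomorphic map
$f_j$. By Lemma \ref{limit} its components omit the values $\pm2\cos1$, and
$f_j(0)$ satisfies \eqref{bounded}. Apply Schottky's theorem and the Schwarz
lemma on complex lines through $0$. We get $\kappa\in(0,1)$, depending only on
the constant in \eqref{bounded}, such that $|f_j-f_j(0)|\le\frac12$ on
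$\overline{B(\kappa)}$. Thus every infinite sequence of such $n$ has a
subsequence along which $r_{n+m}\ge\kappa r_n$.
\end{proof}

\subsection{The shear}
For $A\in\SL(2,\CC)$ write
\[
X=A-\tfrac12(\tr A)I,\qquad s=\tfrac14(\tr A)^2-1,\qquad X^2=sI .
\]
If the pair $(A,C)$ is irreducible, then $R_C=XC-CX$ anticommutes with $X$, and
\[
\det R_C=2-\tr(ACA^{-1}C^{-1})\ne0 .
\]
If $(A,C')$ is also irreducible, then $R_{C'}R_C^{-1}$ commutes with the
non-scalar matrix $X$. Therefore
\[
R_{C'}R_C^{-1}=\mu I+\nu X ,
\]
where $\mu$ and $\nu$ are holomorphic, conjugation invariant functions of the
triple. We define its \emph{shear} by
\[
u(A,C,C')=\nu/\mu\in\CC\cup\{\infty\}.
\]
When $s=0$ we have $\mu^2=\det(R_{C'}R_C^{-1})\ne0$. Hence $u$ is finite and
holomorphic near every such triple with parabolic $A$.

\begin{lemma}\label{parabolic}
Fix irreducible characters for the pairs $(A,C)$ and $(A,C')$, with the same
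trace $\tr A=\pm2$. Then the character of $(A,C,C')$ is a polynomial function
$\mathcal{P}(u)$ of the shear.
\end{lemma}
\begin{proof}
Fix one such triple. Every other is conjugate to $(A,C,TC'T^{-1})$ with
$T=I+zX$, $z\in\CC$, and its character is polynomial in $z$. Since
$TR_{C'}T^{-1}=(I+2zX)R_{C'}$, its shear is $u(A,C,C')+2z$.
\end{proof}

We also use the formula
\[
e^{zX}=\cosh(z\sqrt s)\,I+\frac{\sinh(z\sqrt s)}{\sqrt s}\,X .
\]
It shows that $I+uX$ is proportional to $e^{zX}$ when
$u=\tanh(z\sqrt s)/\sqrt s$. For $|su^2|<1$ one solution of this equation is
\begin{equation}\label{log}
z=\sum_{k=0}^\infty\frac{s^ku^{2k+1}}{2k+1}.
\end{equation}

\subsection{Large tubes}
\begin{proposition}\label{large}
For every $\delta>0$ there is $\Omega$ such that $w_n>\Omega$ implies
\[
r_n\ge w_n^{-\delta}\,r_{n-1}.
\]
\end{proposition}
\begin{proof}
Suppose that $r_n<w_n^{-\delta}r_{n-1}$ along a sequence with $w=w_n\to\infty$.
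We use the variable $x=t/r_n$ and put $R=w^{\delta/2}$. Since $r_n<r_{n-1}$,
\begin{equation}\label{osc}
\max_{|x|\le1}|F_n(x)-F_n(0)|=1 .
\end{equation}
On the other hand, by the Schwarz lemma,
\begin{equation}\label{frozen}
|F_i(x)-F_i(0)|\le w^{-\delta/2}\quad\text{for $|x|\le R$ and $i<n$}.
\end{equation}
We will contradict \eqref{osc}. Take the chain of Lemma \ref{chain}, and let
$X$ and $s$ be associated with the image of $a$. By \eqref{xi} and
\eqref{frozen}, $s\to0$ uniformly for $|x|\le R$. We may assume that the
characters of $(a,c_0)$ and $(a,c_l)$ at $x=0$ converge. By \eqref{frozen} they
converge to the same non-elementary limits uniformly for $|x|\le R$. Let
$\mathcal{P}$ be the corresponding polynomial map of Lemma \ref{parabolic}.

\emph{Step 1. The sum of shears.} The functions $u_j=u(a,c_{j-1},c_j)$ are
uniformly bounded for $|x|\le R$. Indeed, by \eqref{frozen}, Lemma \ref{nonel}
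and \textbf{C2}, any sequence of these triples has a subsequence converging,
after conjugation, to a triple with parabolic $A$ and irreducible pairs. Define
$z_j$ from $u_j$ by \eqref{log}, and let $Z=z_1+\dots+z_l$. This function is
holomorphic, and
\[
|Z|\le Cw\quad\text{for }|x|\le R.
\]
Multiplying the matrices $R_{c_j}R_{c_{j-1}}^{-1}$, we see that
$R_{c_l}R_{c_0}^{-1}$ is proportional to $e^{ZX}$.

\emph{Step 2. The equation for the last shear.} Let $u=u(a,c_0,c_l)$. For
$|x|\le1$ the character of this triple is bounded, by \eqref{osc}. So $u$ is
bounded there, by the same compactness argument. Define $z$ from $u$ by
\eqref{log} for $|x|\le1$. Then $e^{(Z-z)X}$ is scalar. At each point,
therefore, either $Z=z$, or $s(Z-z)^2=-\pi^2k^2$ with an integer $k\ge1$. The
continuous function $s(Z-z)^2$ is thus a constant $-\pi^2k^2$ with $k\ge0$, and
$Z=z$ if $k=0$. For all $|x|\le R$ define a polynomial in $\zeta$ by
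\[
q_x(\zeta)=\begin{cases}
\zeta-Z(x)&\text{if }k=0,\\
s(x)(\zeta-Z(x))^2+\pi^2k^2&\text{if }k\ge1.
\end{cases}
\]
For $|x|\le1$ it has the root $z(x)$. For any $|x|\le R$ and any root $\zeta$
we have $e^{\zeta X}=\pm e^{ZX}$, and hence
\begin{equation}\label{root}
u(x)=\frac{\tanh(\zeta\sqrt s)}{\sqrt s}.
\end{equation}

\emph{Step 3. The limit equation.} Since $|Z(0)-z(0)|\le Cw$, we have $k\le
Cw$, and $|s(0)|\ge cw^{-2}$ if $k\ge1$. So the coefficients of $q_x$ are
$O(w^2)$ for $|x|\le R$, and the leading coefficient of $q_0$ has modulus at
least $cw^{-2}$. Divide $q$ by a constant so that the maximum of the norm of
its coefficient vector on $|x|\le1$ equals $1$. For large $n$ this norm is then
at most $Cw^4\le R^{9/\delta}$ on $|x|\le R$. By the three circles theorem it
is at most $|x|^{9/\delta}$ for $1\le|x|\le R$.

We may therefore assume that $q$ converges locally uniformly on $\CC^N$ to a
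limit $q^\infty\not\equiv0$. Since $q^\infty_x$ has a root for every $x\in
B(1)$, its degree in $\zeta$ is positive. Let $D\ne\CC^N$ be the zero set of
its leading coefficient. If $x_n\to x\notin D$, then by Hurwitz's theorem the
polynomials $q_{x_n}$ have a bounded sequence of roots. By \eqref{root},
$u(x_n)$ is bounded. Thus $u$ is locally uniformly bounded on the connected
open set
\[
\mathcal{O}=B(1)\cup(\CC^N\setminus D).
\]

\emph{Step 4. The limit family.} Let $\chi_n(x)$ be the character of
$(a,c_0,c_l)$. Let $K\subset\mathcal O$ be compact and connected, with $0\in K$
and $|u|\le C_K$ on $K$ for large $n$. If $x_n\in K$ and $\chi_n(x_n)$
converges, then by \textbf{C2} and Lemma \ref{parabolic} its limit is
$\mathcal P(\zeta)$ for some $|\zeta|\le C_K$. Hence for large $n$ the function
$|\chi_n|$ omits on $K$ the value
\[
1+\max_{|\zeta|\le C_K}|\mathcal P(\zeta)|,
\]
and is smaller than this value at $0$. By connectedness, $\chi_n$ is uniformly
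bounded on $K$.

So we may assume that $\chi_n\to\chi$ locally uniformly on $\mathcal O$. By
Lemma \ref{limit}, each component of $\chi$ omits a dense subset of $[-2,2]$. A
non-constant component would be an open map, and would omit the whole segment.
Composing it with a conformal map of the complement of the segment into the
unit disk, we would get a non-constant bounded holomorphic function on
$\CC^N\setminus D$. This is impossible by the Riemann extension theorem and
Liouville's theorem. Hence $\chi$ is constant.

The functions $\chi_n$ are holomorphic across $D$. By the maximum principle, on
disks whose boundaries avoid $D$, they converge to this constant locally
uniformly on all of $\CC^N$. If $W_n$ is a four-holed sphere, then $F_n$ is a
polynomial function of $\chi_n$, and also converges to a constant. If $W_n$ is
a one-holed torus, then by \textbf{C2} and \textbf{C3} the functions $F_n$ are
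locally uniformly bounded, and any limit takes at most two values, so again it
is constant. This contradicts \eqref{osc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{porous}]
Fix $\delta>0$ and $m\ge1$, and take any $\Omega\ge2$ for which Proposition
\ref{large} holds. At most $\Lambda_n/\log\Omega$ of the indices $i\le n$ have
$w_i>\Omega$. The other indices can be divided into at most
\[
\frac nm+\frac{\Lambda_n}{\log\Omega}+1
\]
intervals of length at most $m$. Apply Proposition \ref{large} to the former
indices and Proposition \ref{small} to these intervals. Since $\Lambda_n\ge
n\log2$, we obtain
\[
\limsup_{n\to\infty}\frac{\log(1/r_n)}{\Lambda_n}
\le\delta+\left(\frac1{m\log2}+\frac1{\log\Omega}\right)\log\frac1\kappa .
\]
Letting $m,\Omega\to\infty$ and then $\delta\to0$ gives \eqref{slow}. This
contradicts Corollary \ref{cor-fast}.
\end{proof}

\section{Geometrically finite groups}

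Theorem \ref{porous} with $\Sigma=\X$ is the implication (iii)$\Rightarrow$(i)
of Theorem \ref{main}, and (ii)$\Rightarrow$(iii) is obvious. The remaining
implication rests on the known principle that a cusp can be opened in any
direction not tangent to the elliptic locus; compare \cite{McM2,Miy}. We give a
direct proof.

\begin{proposition}
If $\Ga$ is geometrically finite, then the discrete faithful characters have
density one at $\Ga$ in $\X$.
\end{proposition}
\begin{proof}
Lift the coordinate ball to a holomorphic family of representations $\rho_t$,
where $\rho_0$ is the inclusion. Let $\Pi_1,\dots,\Pi_k$ represent the
conjugacy classes of maximal parabolic subgroups. For a cyclic $\Pi_i$ with
generator $p_i$, set $s_i(t)=\frac14(\tr\rho_t(p_i))^2-1$. Let
$\mathcal{G}_\vep$ be the set of $t$ such that each $s_i(t)$ either vanishes or
satisfies $|\arg s_i(t)|\le\pi-\vep$.

If $s_i\not\equiv0$, the argument of its lowest homogeneous term is uniformly
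distributed on the unit ball. So the complement of $\mathcal G_\vep$ has upper
density at most $k\vep/\pi$ at $0$. It suffices to prove that $\rho_t$ is
discrete and faithful for all sufficiently small $t\in\mathcal G_\vep$.

Choose an invariant family of disjoint open horoballs at the parabolic points,
and a point $o$ outside them in the convex hull of the limit set. The part of
the hull outside the horoballs lies within some distance $d$ of the orbit $\Ga
o$. Let $H$ be large, and let $g\in\Ga$ move $o$ by at least $H$. In the part
of $[o,go]$ outside the horoballs, choose a maximal $H$-separated set
containing the endpoints. Between consecutive points of this set, the segment
lies in a single horoball, except within distance $H$ of its ends. Replace
these points by orbit points $o=h_0o,h_1o,\dots,h_mo=go$ at distance at most
$d$. Then
\[
h_{j-1}^{-1}h_j\in\mathcal{S}=\Phi\cup\bigcup_i\Phi\,\Pi_i\,\Phi,
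\]
where $\Phi$ is a finite symmetric set depending on $H$.

The broken geodesic with vertices $h_jo$ has sides of length at least $H-2d$.
The Gromov products at its vertices are at most $3d$. For large $H$ its angles
are therefore at least some $\varphi>0$ depending only on $d$. Fix $H$ so large
that every broken geodesic with sides at least $H-2d-1$ and angles at least
$\varphi/2$ has endpoints at distance at least $1$.

We claim that, as $t\to0$ in $\mathcal G_\vep$, the points $\rho_t(h)o$
converge to $\rho_0(h)o$ uniformly in $h\in\mathcal S$, in the Euclidean metric
of the ball model centered at $o$. It is enough to check that, as $t\to0$ and
$p\to\infty$ in $\Pi_i$, the matrix $\rho_t(p)$ converges projectively to the
nilpotent matrix associated with the fixed point of $\Pi_i$. For a group of
rank two this holds because its image remains a parabolic lattice. For a cyclic
group, change the sign of $\rho_t(p_i)$ so that its trace is close to $2$. Let
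$X$ be its traceless part, and write $\sqrt{s_i}=\sinh\lambda$ with $\lambda$
small. The $j$-th power is proportional to
\[
X+\sinh\lambda\,\coth(j\lambda)\,I ,
\]
or to $X+j^{-1}I$ if $\lambda=0$. On $\mathcal G_\vep$ we have $|\re\lambda|\ge
c_\vep|\lambda|$. Since $|\coth\zeta|\le1+1/|\re\zeta|$, the coefficient of $I$
is $O(|\lambda|+1/|j|)$. This proves the claim.

It follows that for small $t\in\mathcal G_\vep$, independently of $g$, the
broken geodesic with vertices $\rho_t(h_j)o$ has sides at least $H-2d-1$ and
angles at least $\varphi/2$. So $\rho_t(g)$ moves $o$ by at least $1$ for all
but finitely many $g$. Hence $\rho_t$ is discrete and has finite kernel, which
is trivial since $\Ga$ is torsion-free.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Bers slices}

\begin{proof}[Proof of Theorem \ref{bers}]
Let $\Ga$ be a geometrically infinite group on the boundary of the Bers slice.
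It has an invariant component $\Omega_0$ with $\Ga\backslash\Omega_0\simeq Y$
\cite{Bers}. It is classical that the monodromy map immerses the space of
projective connections on $Y$ into $\X$. Let $\Sigma$ be the resulting germ of
a submanifold at $\Ga$. It has dimension $3g-3=\frac12\dim\X$. Its tangent
vectors are the Eichler classes of the closed forms
\[
\phi(z)\begin{pmatrix}z&-z^2\\1&-z\end{pmatrix}dz ,
\]
where $\phi$ is a holomorphic quadratic differential for $\Ga$ on $\Omega_0$.
By Theorem \ref{porous}, it remains to show that $\Sigma$ is full.

The end of $M$ facing $Y$ has a neighborhood disjoint from $\E$. It is foliated
by the surfaces $S_\tau$ at distance $\tau$ from a smooth strictly convex
surface. Pull the above form back to this neighborhood along the normal
geodesics. The matrix is nilpotent and fixes the endpoint $z$ of the geodesic,
so its norm is $O(e^{-\tau})$. The same bound holds for $dz$. The area of
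$S_\tau$ is $O(e^{2\tau})$, so the form is square integrable on this end.

If $\alpha$ and $\alpha'$ are closed and square integrable on this end, then
\[
\int_{S_\tau}\tr(\alpha\wedge\alpha')
\]
is both independent of $\tau$ and integrable in $\tau$, and hence vanishes.
Therefore the classes which have a square integrable representative on this end
form an isotropic subspace of $T_\Ga\X$ for the non-degenerate cup product
pairing. This subspace contains $T_\Ga\Sigma$, which has half the dimension, so
it equals $T_\Ga\Sigma$. It also contains $\mathcal V$. Thus $\Sigma$ is full.
\end{proof}

\end{document}
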